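# Uniqueness of centered solutions to the $L_p$ Minkowski problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $0<p<1$ a convex body with centroid at the origin is determined by its $L_p$ surface area measure among all convex bodies containing the origin. For $p=0$ the same holds up to dilations of direct summands. No symmetry or regularity is assumed. The proof uses the toric Kähler–Einstein equation of a log-concave measure to control a coupling of two convex bodies.

## 1. Introduction

Uniqueness in Minkowski problems is a central question of convex geometry. Let $p<1$, and let $K\subseteq\mathbb R^n$ be a convex body containing the origin, with support function $h_K$ and surface area measure $S_K$. Its $L_p$ surface area measure is
$$dS_{p,K}=h_K^{1-p}\,dS_K .$$
For $p=0$ this is $n$ times the cone-volume measure. Prescribing $S_{p,K}$ is the weak form of the equation
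$$h^{1-p}\det(\nabla^2h+hI)=f\qquad\text{on }S^{n-1}.\tag{1.1}$$
Firey [Fir74] showed that for $p=0$ and constant $f$ the only origin-symmetric solution is a ball, and he conjectured that the symmetry assumption is unnecessary. For general $f$, however, there can be many solutions [CLZ19, NS26].

We answer Firey's question with the ball replaced by an arbitrary *centered* body, meaning one whose centroid is the origin.

**Theorem A** (= Theorem 4.2). *Let $n\ge2$ and $0\le p<1$. Let $K\subseteq\mathbb R^n$ be a centered convex body. Let $L$ be any convex body containing the origin, possibly on its boundary, such that $S_{p,L}=S_{p,K}$.*

(a) *If $p>0$, then $L=K$.*

(b) *If $p=0$, then $L$ is centered. Consequently, $K=K_1\oplus\dots\oplus K_l$ and $L=a_1K_1\oplus\dots\oplus a_lK_l$, where the $K_i$ are centered bodies in complementary subspaces, $a_i>0$, and $\prod_i a_i^{\dim K_i}=1$. In particular, $L=K$ unless $K$ is a nontrivial direct sum.*

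The surface area measure of a nontrivial direct sum is singular. Hence, if (1.1) has a centered solution for some $0\le p<1$, it has no other solution.

The closest earlier result is due to Liu, Sun and Xiong. It extends the recent proof of the logarithmic Brunn–Minkowski conjecture [OAI26], and it requires *both* bodies to be centered.

**Proposition 1.1** (*cf.* [LSX26, Theorems 1.3 and 1.5]). *Let $n\ge2$, and let $K,L\subseteq\mathbb R^n$ be centered convex bodies. If $S_{p,K}=S_{p,L}$ for some $0<p<1$, then $K=L$. Moreover, $S_{0,K}/|K|=S_{0,L}/|L|$ if and only if $K=\bigoplus_iK_i$ and $L=\bigoplus_ia_iK_i$ for centered bodies $K_i$ in complementary subspaces and numbers $a_i>0$.*

Theorem A removes the hypothesis on $L$. Since $S_{p,L}$ is not translation invariant, that hypothesis cannot be arranged by normalization. We use Proposition 1.1 only for the direct-sum description in (b), after $L$ has been shown to be centered.

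Uniqueness among all convex bodies was known in special cases. For a ball it is due to Andrews [And99] when $n=3$ and $p=0$, and to Brendle, Choi and Daskalopoulos [BCD17] in general. Gage [Gag93] treated smooth origin-symmetric $K$ in the plane for $p=0$. Densities close to a constant, which need not have a centered solution, are treated in [CFL22, BS24].

**Example 1.2.** In Theorem A(b), it is not enough for the origin to be close to the centroid of $K$. Take $a,b>0$ with $a+b=1$, take $|t|<1$, and put
$$\nu_1=(1+bt)(a,1),\quad \nu_2=(1-bt)(-a,1),\quad \nu_3=(1+at)(-b,-1),\quad \nu_4=(1-at)(b,-1).$$
These vectors sum to zero, so there is a quadrilateral $K$ whose $i$th edge has outer normal $\nu_i$ and length $|\nu_i|$. Place the origin at the midpoint of the diagonal separating edges $1,2$ from edges $3,4$. The cones over edges $1$ and $2$ then have equal areas, and so do those over edges $3$ and $4$. Thus $K$ and its mirror image in the vertical axis have the same cone-volume measure.

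If $a\ne b$ and $t\neq0$, the two bodies are distinct and are not parallelograms. As $(a,t)\to(\frac12,0)$, both converge to a centered rhombus.

The theorem also fails for $-n<p<0$, even for pairs of origin-symmetric bodies [Mil24].

### 1.1. Idea of the proof

The main work goes into the following inequality. For origin-symmetric bodies in the plane it is Gage's inequality; see [Gag93, BLYZ12].

**Proposition B** (= Proposition 4.1). *If $K,L\subseteq\mathbb R^n$ are centered convex bodies, then*
$$\frac1{|L|}\int\frac{h_L^2}{h_K}\,dS_L\le\frac1{|K|}\int h_L\,dS_K .$$

To prove it, we first replace the bodies by smooth log-concave measures. A log-concave measure with barycenter at the origin has a moment map, which solves a weighted toric Kähler–Einstein equation [WZ04, BB13, CEK15]. A Bochner identity for this structure yields an inequality between $n\times n$ matrices (Lemma 3.2). We then localize the two measures with a common Brownian motion, as in Eldan [Eld13], at rates for which the matrix inequality gives the drift a sign. This is done in Section 3.

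Bochner identities in moment coordinates were used in [OAI26, LSX26], with Hessians as test tensors. The idea of basing a sharp matrix estimate on the symmetric gradient comes from the outline of the proof of Dar's conjecture in [Dar26]. We have not compared the two estimates in detail and claim no priority for Lemma 3.2. We prove it in full, and no result of [Dar26] is used.

In Section 4 we apply Proposition B to $K$ and the centered translate of $L$. The hypothesis $S_{p,L}=S_{p,K}$ forces equality in a Cauchy–Schwarz inequality, and this shows that the translation is trivial.

## 2. Preliminaries

This section fixes notation and collects the analytic tools. Our reference for convex bodies is [Sch14].

### 2.1. Convex bodies

A convex body is a compact convex set with nonempty interior, and $|K|$ denotes its volume. We have
$$\int u\,dS_K(u)=0,\qquad\int h_K\,dS_K=n|K|.$$
The support of $S_K$ spans $\mathbb R^n$. The measure $S_K$ depends weakly continuously on $K$ and determines $K$ up to translation.

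### 2.2. Log-concave measures

We call $V\in C^\infty(\mathbb R^n)$ *regular* if $\varepsilon I\le D^2V\le\Lambda I$ for some constants $0<\varepsilon\le\Lambda$. Let $\mu_V$ be the probability measure proportional to $e^{-V}dx$. In $L^2(\mu_V)$, the formal adjoint of $\partial_j$ is $\delta_j=(\partial_jV)-\partial_j$. Repeated indices are summed.

For random vectors we write
$$\operatorname{Cov}(\xi,\zeta)=\mathbb E\big[(\xi-\mathbb E\xi)\zeta^{\mathsf T}\big],\qquad\operatorname{cov}(\xi,\zeta)=\operatorname{tr}\operatorname{Cov}(\xi,\zeta).$$
If $X\sim\mu_V$, then $\mathbb E\nabla V(X)=0$ and $\operatorname{Cov}(\nabla V(X),X)=I$. If $0<Q\le D^2V\le Q'$ for constant matrices $Q,Q'$, the Cramér–Rao and Brascamp–Lieb [BL76] inequalities give
$$(Q')^{-1}\le\operatorname{Cov}(X,X)\le Q^{-1}.\tag{2.1}$$

We also need Caffarelli's contraction theorem [Caf00, Kol11]: if $D^2V_1\le\alpha I$ and $D^2V_2\ge\beta I>0$ in the sense of distributions, then the Brenier map from $\mu_{V_1}$ to $\mu_{V_2}$ is $\sqrt{\alpha/\beta}$-Lipschitz.

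### 2.3. Moment maps

The existence of moment maps is proved in [BB13, CEK15], upper Hessian bounds are in [Kla14], and identity (2.2) below is from [Fat19]. We include a proof because we need two-sided bounds and a bound on third derivatives.

**Lemma 2.1.** *Let $V$ be regular, and suppose that $\mu_V$ has barycenter $0$. There is a regular $\varphi$ such that $\nabla\varphi$ pushes $\mu_\varphi$ forward to $\mu_V$. Put*
$$z=(\nabla\varphi)^{-1},\qquad G=Dz,\qquad H=G^{-1}=D^2\varphi\circ z .$$
*Then $\Lambda^{-1}I\le H\le\varepsilon^{-1}I$, $|DH(x)|=O(1+|x|)$, and*
$$\delta_jH_{ij}=x_i.\tag{2.2}$$

*Proof.* Let $\mathcal C$ be the set of functions $\Phi$ with $\Lambda^{-1}I\le D^2\Phi\le\varepsilon^{-1}I$ in the sense of distributions, $\Phi(0)=0$ and $\nabla\Phi(0)=0$. This set is convex, and it is compact for locally uniform convergence.

For $\Phi\in\mathcal C$, let $\nabla\psi$ be the Brenier map from $\mu_\Phi$ to $\mu_V$. By the contraction theorem, it is $\varepsilon^{-1}$-Lipschitz and its inverse is $\Lambda$-Lipschitz. Hence
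$$\Phi\longmapsto\psi-\psi(0)-\langle\nabla\psi(0),\cdot\rangle$$
maps $\mathcal C$ to itself. The vectors $\nabla\psi(0)$ are bounded because $\int\nabla\psi\,d\mu_\Phi=0$. So this map is continuous, by compactness and the uniqueness of Brenier maps.

The Schauder–Tychonoff theorem gives a fixed point $\varphi$. The fields $\nabla\varphi$ and $\nabla\psi$ differ by a constant, and both have mean zero under $\mu_\varphi$, so they coincide. Thus, in the Alexandrov sense,
$$\log\det D^2\varphi=F:=V(\nabla\varphi)-\varphi+\text{const}.$$
The function $F$ is locally Lipschitz. Caffarelli's interior $C^{2,\alpha}$ estimate [Caf90] and Schauder theory show that $\varphi$ is smooth.

Fix $z_0$, let $r=(1+|z_0|)^{-1}$, and consider $y\mapsto r^{-2}\varphi(z_0+ry)$ on the unit ball, with its affine part at $0$ subtracted. Its Hessian has the same bounds as that of $\varphi$. The gradient of its log-determinant is
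$$r\nabla F=r\big(D^2\varphi\,\nabla V(\nabla\varphi)-\nabla\varphi\big),$$
which is bounded independently of $z_0$. We obtain a uniform interior $C^{2,\alpha}$ bound. This makes $r\nabla F$ uniformly $C^\alpha$ in $y$, and the differentiated equation gives a uniform interior $C^3$ bound. Therefore $|D^3\varphi(z_0)|=O(1+|z_0|)$, which implies the bound on $DH$.

Finally, for a test function $f$,
$$\int H_{ij}\partial_jf\,d\mu_V=\int\partial_i(f\circ\nabla\varphi)\,d\mu_\varphi=\int x_if\,d\mu_V .\qquad\square$$

Define
$$\mathcal Af=\delta_a(H_{ab}\partial_bf)=x_b\partial_bf-H_{ab}\partial_a\partial_bf .$$
We will use the following identity, which also appears in [LSX26, Section 3.1]:
$$\delta_j\big(H_{ia}H_{jb}\partial_a\partial_bf\big)=H_{ia}\partial_a(\mathcal Af-f).\tag{2.3}$$
To check it, note that $H_{ia}\partial_aH_{jb}=\varphi_{ijb}\circ z$ is symmetric in $i,j,b$. By (2.2), both sides are then equal to
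$$H_{ia}x_b\,\partial_a\partial_bf-(\varphi_{iab}\circ z)\,\partial_a\partial_bf-H_{ia}H_{jb}\,\partial_a\partial_b\partial_jf .$$

## 3. The coupling

We call a triple $(V,U_1,U_2)$ *admissible* if $V$ is regular, $U_1$ and $U_2$ are smooth with bounded Hessians, and
$$\begin{pmatrix}D^2V&D^2U_1\\D^2U_1&D^2U_2\end{pmatrix}\ge0\quad\text{everywhere.}\tag{3.1}$$
This section is devoted to a functional version of Proposition B.

**Proposition 3.1.** *Let $(V,U_1,U_2)$ be admissible, let $\bar V$ be regular, and let $\eta>0$. There is a coupling of $X\sim\mu_V$ and $Y\sim\mu_{\bar V}$ such that*
$$\operatorname{cov}\big(X,\nabla\bar V(Y)\big)+\operatorname{cov}\big(Y,\nabla U_2(X)\big)\ge2\operatorname{cov}\big(X,\nabla U_1(X)\big)-\eta .$$

We first prove an inequality that involves only $\mu_V$. It will then be applied at every instant of a random process.

### 3.1. The matrix inequality

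**Lemma 3.2.** *Let $(V,U_1,U_2)$ be admissible, and let $X\sim\mu_V$ have covariance matrix $A$. For every symmetric matrix $C$,*
$$2\operatorname{cov}\big(ACX,\nabla U_1(X)\big)\le\operatorname{tr}\big((AC)^2\big)+\operatorname{cov}\big(X,\nabla U_2(X)\big).$$

After a translation, we may assume that $\mathbb EX=0$. Write $\mu=\mu_V$ and $P=AC$, and use the notation of Lemma 2.1. Let $H^1(\mu)$ be the weighted Sobolev space, in which test functions are dense. The symmetric gradient of a vector field $Z$ is
$$e(Z)_{ij}=\tfrac12(\partial_iZ_j+\partial_jZ_i).$$

**Lemma 3.3.** *There is a smooth vector field $Z\in H^1(\mu)$ with $|D^2Z|/(1+|x|)\in L^2(\mu)$ such that $T:=He(Z)H$ satisfies*
$$\mathbb E\,[T_{ij}\partial_jZ'_i]=\mathbb E\,\langle Px,Z'\rangle\qquad\text{for all }Z'\in H^1(\mu).\tag{3.2}$$
*In particular, $\delta_jT_{ij}=(Px)_i$.*

*Proof.* For compactly supported $Z$, integration by parts gives
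$$\mathbb E(\delta_iZ_i)^2=\mathbb E[\partial_iZ_j\,\partial_jZ_i]+\mathbb E\langle D^2V\,Z,Z\rangle .$$
Hence, on all of $H^1(\mu)$,
$$\mathbb E|DZ|^2\le2\,\mathbb E|e(Z)|^2+\Lambda\,\mathbb E|Z|^2.\tag{3.3}$$
Next, the identity $\mathbb E[f^2\langle x,\nabla V\rangle]=n\mathbb Ef^2+2\mathbb E[f\langle x,\nabla f\rangle]$ and the uniform convexity of $V$ show that multiplication by $|x|$ is bounded from $H^1(\mu)$ to $L^2(\mu)$. By Rellich's theorem, the inclusion $H^1(\mu)\subseteq L^2(\mu)$ is therefore compact.

The kernel of $e$ is the space $\mathcal R$ of fields $\Omega x+v$ with $\Omega$ skew-symmetric. By (3.3) and compactness, $\|e(Z)\|_{L^2(\mu)}$ is an equivalent norm on $H^1(\mu)/\mathcal R$. The right-hand side of (3.2) vanishes on $\mathcal R$, because $\mathbb EX=0$ and $PA$ is symmetric. Since $H$ is bounded above and below, the Riesz representation theorem gives a solution $Z$ of (3.2).

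This field solves the system
$$-\partial_j\big(H_{ia}H_{jb}\,e(Z)_{ab}\big)=(Px)_i-T_{ij}\partial_jV .$$
The system has smooth coefficients and satisfies the Legendre–Hadamard condition uniformly, so $Z$ is smooth. On a ball $B(x_0,r)$ with $r=(1+|x_0|)^{-1}$, the leading coefficients have Lipschitz constant $O(1/r)$, and the right-hand side is $O\big((1+|DZ|)/r\big)$. Apply the interior $H^2$ estimate [GM12, Chapter 4], rescaled, to $Z$ minus its average on this ball. We get
$$r^2\int_{B(x_0,r/2)}|D^2Z|^2\,dx\le c\int_{B(x_0,r)}(1+|DZ|^2)\,dx$$
with $c$ independent of $x_0$. The oscillation of $V$ on these balls is uniformly bounded, so the same estimate holds with $d\mu$ in place of $dx$. Summing over a cover with bounded overlap proves the lemma. $\square$

*Proof of Lemma 3.2.* Write $e=e(Z)$, and define
$$B=He=TG,\qquad N_{kij}=\tfrac12(\partial_iB_{kj}+\partial_jB_{ki}),\qquad\tilde N_{kij}=G_{kl}H_{ia}H_{jb}N_{lab}.$$
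Since $G$ and $H$ are positive definite, $N_{kij}\tilde N_{kij}\ge0$.

We first compute $\tilde N$. The matrix $G$ is a Hessian, so $\partial_aG_{kl}$ is totally symmetric. Differentiating $GB=e$ gives
$$G_{kl}\partial_aB_{lb}=\partial_ae_{kb}-\big((\partial_kG)B\big)_{ab}.$$
We also have $\partial_ae_{kb}+\partial_be_{ka}=\partial_ke_{ab}+\partial_a\partial_bZ_k$ and $\partial_kH=-H(\partial_kG)H$. Together these give
$$2\tilde N_{kij}=\partial_kT_{ij}+H_{ia}H_{jb}\,\partial_a\partial_bZ_k .$$
Apply $\delta_j$ to this equation. Using $\delta_j\partial_k=\partial_k\delta_j-\partial_j\partial_kV$, Lemma 3.3 and (2.3), we obtain
$$2\delta_j\tilde N_{kij}=P_{ik}-T_{ij}\,\partial_j\partial_kV+H_{ia}\partial_aW_k,\qquad W_k:=\mathcal AZ_k-Z_k.\tag{3.4}$$

Let $\chi(x)=\chi_1(x/\rho)$, where $0\le\chi_1\le1$ is a test function equal to $1$ on the unit ball. Multiply (3.4) by $\chi B_{ki}$ and integrate by parts. Since $B_{ki}H_{ia}=T_{ka}$, this yields
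$$\begin{aligned}2\,\mathbb E[\chi N_{kij}\tilde N_{kij}]+\mathbb E[\chi\operatorname{tr}(D^2V\,TGT)]={}&\mathbb E[\chi\operatorname{tr}(PB)]+\mathbb E[\chi\langle Px,W\rangle]\\&-\mathbb E\big[\partial_j\chi\,(2B_{ki}\tilde N_{kij}+T_{kj}W_k)\big].\end{aligned}$$
We let $\rho\to\infty$ in each of the three terms on the right.

By Lemmas 2.1 and 3.3, the fields $B$, $T$, $\tilde N/(1+|x|)$ and $W/(1+|x|)$ lie in $L^2(\mu)$. The function $(1+|x|)|\nabla\chi|$ is uniformly bounded and vanishes for $|x|<\rho$. So the third term tends to $0$.

The second term also tends to $0$, because by (2.2)
$$\mathbb E[\chi x_l\,\mathcal AZ_k]=\mathbb E[H_{ab}\,\partial_a(\chi x_l)\,\partial_bZ_k]\longrightarrow\mathbb E[H_{lb}\partial_bZ_k]=\mathbb E[x_lZ_k].$$

For the first term, note that $z$ is Lipschitz. So (3.2) and (2.2) give
$$\mathbb EB_{ki}=\mathbb E[T_{kj}\partial_jz_i]=P_{kl}\,\mathbb E[x_lz_i]=P_{kl}\,\mathbb E[H_{lj}G_{ji}]=P_{ki}.$$
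We conclude that
$$\mathbb E\operatorname{tr}(D^2V\,TGT)\le\operatorname{tr}(P^2).\tag{3.5}$$

Finally, the matrix $\left(\begin{smallmatrix}TGT&-T\\-T&H\end{smallmatrix}\right)$ is positive semidefinite. Pairing it with (3.1) gives
$$2\operatorname{tr}(T\,D^2U_1)\le\operatorname{tr}(D^2V\,TGT)+\operatorname{tr}(H\,D^2U_2).$$
The lemma follows by taking expectations and using (3.2), (3.5) and (2.2). $\square$

### 3.2. The coupling as a localization process

*Proof of Proposition 3.1.* Choose $\varepsilon$ and $\Lambda$ that work for both $V$ and $\bar V$.

**Step 1: the process.** For vectors $\theta,\bar\theta$ and symmetric matrices $Q_0,Q_2>-\varepsilon I$, consider the probability measures
$$d\mu_t\propto e^{\langle\theta,x\rangle-\frac12\langle Q_0x,x\rangle}d\mu_V,\qquad d\bar\mu_t\propto e^{\langle\bar\theta,y\rangle-\frac12\langle Q_2y,y\rangle}d\mu_{\bar V}.$$
The parameters will depend on a time $t$. Let $a,\bar a$ be the barycenters of these measures and $A,\bar A$ their covariance matrices. Let $C$ be the unique positive definite solution of
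$$CAC=\bar A^{-1},$$
and put $C_k=(CA)^kC$ for $0\le k\le3$. The $C_k$ are symmetric, positive definite and smooth in the parameters.

Let $w$ be a standard Brownian motion in $\mathbb R^n$. With zero initial values, solve
$$d\theta=C^{1/2}dw+C_0a\,dt,\qquad d\bar\theta=CAC^{1/2}dw+C_2\bar a\,dt,\qquad dQ_k=C_k\,dt\quad(0\le k\le3).$$
A solution exists up to a possible explosion time. Since $C_{k+1}=CA\,C_k=C_k\,AC$, we have
$$\begin{pmatrix}Q_k&Q_{k+1}\\Q_{k+1}&Q_{k+2}\end{pmatrix}=\int_0^t\begin{pmatrix}I\\CA\end{pmatrix}C_k\begin{pmatrix}I&AC\end{pmatrix}ds\ \ge0\qquad(k=0,1).\tag{3.6}$$
By (2.1),
$$Q_0+\varepsilon I\le A^{-1}\le Q_0+\Lambda I,\qquad Q_2+\varepsilon I\le\bar A^{-1}\le Q_2+\Lambda I.\tag{3.7}$$

**Step 2: deterministic bounds.** Put $R=(Q_0+\varepsilon I)^{-1}$. By (3.7), $R\ge A$ and $Q_2+\Lambda I\ge C_1$. Therefore
$$\frac d{dt}\operatorname{tr}\big(R(Q_2+\Lambda I)\big)\le\operatorname{tr}(RC_2)-\operatorname{tr}(RCRC_1).$$
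The right-hand side does not depend on the choice of linear coordinates. Choose them so that $A=I$ and $C=\operatorname{diag}(c_i)$. Then $R_{ii}\ge1$, and the right-hand side equals
$$\sum_iR_{ii}c_i^3-\sum_{i,j}R_{ij}^2c_i^2c_j\le0 .$$
It follows that
$$\operatorname{tr}\big((CA)^2\big)=\operatorname{tr}(\bar A^{-1}A)\le\operatorname{tr}\big(R(Q_2+\Lambda I)\big)\le n\Lambda/\varepsilon=:\kappa^2 .$$

Thus $C\le\kappa A^{-1}\le\kappa(Q_0+\Lambda I)$ and $C_{k+1}\le\kappa C_k$. By Grönwall's lemma, all $Q_k$ are bounded by deterministic constants on bounded time intervals. On such intervals $a$ and $\bar a$ grow at most linearly in $\theta$ and $\bar\theta$, since $\partial a/\partial\theta=A$ and $\partial\bar a/\partial\bar\theta=\bar A$ are bounded. Hence there is no explosion.

Also, $\varepsilon^{-1}C^2\ge CAC\ge\varepsilon I$, so $C\ge\varepsilon I$. We record that
$$Q_0\ge\varepsilon tI,\qquad Q_1\le\kappa Q_0.\tag{3.8}$$

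**Step 3: the drift.** By Itô's formula, the densities of the two measures satisfy
$$d\mu_t(x)=\mu_t(x)\langle x-a,C^{1/2}dw\rangle,\qquad d\bar\mu_t(y)=\bar\mu_t(y)\langle y-\bar a,CAC^{1/2}dw\rangle .$$
In particular, $\mathbb E\mu_t=\mu_V$ and $\mathbb E\bar\mu_t=\mu_{\bar V}$. Put
$$\xi_i=\int\nabla U_i\,d\mu_t,\qquad\bar\xi=\int\nabla\bar V\,d\bar\mu_t,\qquad J_i=\operatorname{Cov}_{\mu_t}(\nabla U_i,x).$$
Integration by parts gives $\operatorname{Cov}_{\bar\mu_t}(\nabla\bar V,y)=I-Q_2\bar A$. Since $\bar ACA=C^{-1}$, we get
$$da=AC^{1/2}dw,\quad d\bar a=C^{-1/2}dw,\quad d\xi_i=J_iC^{1/2}dw,\quad d\bar\xi=(I-Q_2\bar A)CAC^{1/2}dw .$$
The drifts of $A$ and $\bar A$ are $-ACA$ and $-C^{-1}$, respectively. By Step 2 and the uniform log-concavity of $\mu_t$ and $\bar\mu_t$, all these processes have bounded diffusion coefficients on bounded time intervals. Their local martingale parts are therefore true martingales.

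Fix $\tau>0$, and let $(X,Y)$ have law $\mathbb E[\mu_\tau\otimes\bar\mu_\tau]$. This is a coupling of $\mu_V$ and $\mu_{\bar V}$. Computing quadratic covariations, we find
$$\begin{aligned}\operatorname{cov}(X,\nabla\bar V(Y))&=\mathbb E\int_0^\tau\big[\operatorname{tr}((CA)^2)-\operatorname{tr}(Q_2A)\big]dt,\\\operatorname{cov}(Y,\nabla U_2(X))&=\mathbb E\int_0^\tau\operatorname{tr}J_2\,dt,\\\operatorname{cov}(X,\nabla U_1(X))&=\mathbb E\int_0^\tau\operatorname{tr}(J_1CA)\,dt+\mathbb E\operatorname{tr}J_1(\tau).\end{aligned}$$
The last term is $O(1/\tau)$, because $\nabla U_1$ is Lipschitz and $A(\tau)\le(\varepsilon\tau)^{-1}I$.

By (3.6), adding $Q_0,Q_1,Q_2$ to the Hessians of $V,U_1,U_2$ preserves admissibility. So Lemma 3.2 applies to $\mu_t$ and gives
$$2\operatorname{tr}(J_1CA)+2\operatorname{tr}(Q_1ACA)\le\operatorname{tr}\big((CA)^2\big)+\operatorname{tr}J_2+\operatorname{tr}(Q_2A).$$
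Pairing (3.6) for $k=1$ with the positive semidefinite matrix $\left(\begin{smallmatrix}ACA&-A\\-A&C^{-1}\end{smallmatrix}\right)$ gives
$$2\operatorname{tr}(Q_2A)\le\operatorname{tr}(Q_1ACA)+\operatorname{tr}(Q_3C^{-1}).$$
Combining these facts, we obtain
$$\begin{aligned}&\operatorname{cov}(X,\nabla\bar V(Y))+\operatorname{cov}(Y,\nabla U_2(X))-2\operatorname{cov}(X,\nabla U_1(X))\\&\qquad\ge\mathbb E\int_0^\tau\big[\operatorname{tr}(Q_1ACA)-\operatorname{tr}(Q_3C^{-1})\big]dt-O(1/\tau)\\&\qquad=\mathbb E\big[\operatorname{tr}(Q_3\bar A)-\operatorname{tr}(Q_1A)\big]_{t=\tau}-O(1/\tau).\end{aligned}\tag{3.9}$$
The last equality uses the drifts of $A$ and $\bar A$, together with $C_3\bar A=(CA)^2=C_1A$.

**Step 4: the terminal term.** All matrices are now evaluated at time $\tau$. For $s>0$, put $\tilde Q_k=Q_k+\Lambda s^{k-2}I$. These matrices are positive definite and still satisfy the block inequalities in (3.6). Taking Schur complements gives $\tilde Q_{k+2}\ge\tilde Q_{k+1}\tilde Q_k^{-1}\tilde Q_{k+1}$, and therefore
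$$\operatorname{tr}(\tilde Q_3\tilde Q_2^{-1})\ge\operatorname{tr}(\tilde Q_2\tilde Q_1^{-1})\ge\operatorname{tr}(\tilde Q_1\tilde Q_0^{-1}).$$
By (3.7), $\bar A\ge\tilde Q_2^{-1}$. Since $\tilde Q_2\ge\Lambda I$, it follows that
$$\operatorname{tr}(Q_3\bar A)\ge\operatorname{tr}(\tilde Q_3\tilde Q_2^{-1})-ns\ge\operatorname{tr}(Q_1\tilde Q_0^{-1})-ns .$$
By (3.7) and (3.8), we have
$$A\le Q_0^{-1},\qquad\tilde Q_0\le\Big(1+\frac\Lambda{\varepsilon\tau s^2}\Big)Q_0,\qquad\operatorname{tr}(Q_1Q_0^{-1})\le n\kappa .$$
Hence
$$\operatorname{tr}(Q_3\bar A)-\operatorname{tr}(Q_1A)\ge-ns-\frac{n\kappa\Lambda}{\varepsilon\tau s^2}.$$
Take $s=\tau^{-1/3}$. For large $\tau$, the right-hand side of (3.9) is then at least $-\eta$. $\square$

## 4. Uniqueness of centered solutions

We first pass from measures back to convex bodies.

**Proposition 4.1.** *If $K,L\subseteq\mathbb R^n$ are centered convex bodies, then*
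$$\frac1{|L|}\int\frac{h_L^2}{h_K}\,dS_L\le\frac1{|K|}\int h_L\,dS_K .$$

*Proof.* Both sides are continuous in the Hausdorff metric, and so is the centroid. We may therefore assume that $K$ and $L$ are centered polytopes. Let $F_i$ be the facets of $L$, with outer unit normals $u_i$, and put $g_i=h_L(u_i)/h_K(u_i)$. In this proof all sums are written out.

Fix a smooth convex function $\psi$ on $\mathbb R$ with $\psi=0$ on $(-\infty,0]$ and $\psi'=1$ on $[1,\infty)$. For $m\ge1$, define
$$\psi_i(x)=\psi\big(m(\langle x,u_i\rangle-h_L(u_i))\big),\qquad V=\frac{|x|^2}{2m}+\sum_i\psi_i,\qquad U_k=\sum_ig_i^k\psi_i\quad(k=1,2).$$
The triple $(V,U_1,U_2)$ is admissible. Define $\bar V$ from $K$ in the same way as $V$ is defined from $L$. Let $(X,Y)$ be the coupling given by Proposition 3.1 with $\eta=1/m$.

As $m\to\infty$, we have $e^{-V}\to\mathbf 1_L$ pointwise, and $e^{-V(x)}\le e^{1-cm\operatorname{dist}(x,L)}$ for some $c>0$ depending only on $L$. Hence
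$$\mathbb EX\to0,\qquad\mathbb E|X|^2=O(1),\qquad\mathbb E\operatorname{dist}(X,L)=O(m^{-2}).$$
Write $\nabla\psi_i=\omega_iu_i$, so that $0\le\omega_i\le m$. Substitute $s=m(\langle x,u_i\rangle-h_L(u_i))$ in the direction $u_i$. Since $\int\psi'e^{-\psi}ds=1$, dominated convergence gives
$$\mathbb E\,\omega_i(X)\longrightarrow\frac{\operatorname{vol}_{n-1}(F_i)}{|L|}.$$
The corresponding statements hold for $Y$ and $K$.

We have $\langle Y,u_i\rangle\le h_K(u_i)+\operatorname{dist}(Y,K)$, and $\mathbb E[\omega_i(X)\operatorname{dist}(Y,K)]=O(1/m)$ for any coupling. Thus
$$\limsup_{m\to\infty}\operatorname{cov}(Y,\nabla U_2(X))\le\frac1{|L|}\int\frac{h_L^2}{h_K}\,dS_L .$$
In the same way,
$$\limsup_{m\to\infty}\operatorname{cov}(X,\nabla\bar V(Y))\le\frac1{|K|}\int h_L\,dS_K .$$
Finally, $\langle x,u_i\rangle\ge h_L(u_i)$ wherever $\omega_i(x)>0$, so
$$\liminf_{m\to\infty}\operatorname{cov}(X,\nabla U_1(X))\ge\frac1{|L|}\int\frac{h_L^2}{h_K}\,dS_L .$$
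Inserting these three bounds into Proposition 3.1 gives the inequality. $\square$

We can now prove the main theorem.

**Theorem 4.2.** *Let $n\ge2$ and $0\le p<1$. Let $K\subseteq\mathbb R^n$ be a centered convex body, and let $L$ be a convex body containing the origin with $S_{p,L}=S_{p,K}$. Then $L$ is centered. If $p>0$, then $L=K$. If $p=0$, then $K=\bigoplus_iK_i$ and $L=\bigoplus_ia_iK_i$ as in Theorem A.*

*Proof.* Put $q=1-p$ and $r=h_L/h_K$. The function $r$ is continuous and nonnegative, and the hypothesis says that
$$dS_K=r^q\,dS_L.\tag{4.1}$$
Let $b$ be the centroid of $L$, and let $h(u)=h_L(u)-\langle b,u\rangle$. This is the support function of the centered body $L-b$, so $h>0$.

For a function $f$ on the sphere, write
$$M(f)=\frac1{n|K|}\int f\,h_K\,dS_K ,$$
which is an average with respect to a probability measure. From (4.1) and $\int u\,dS_K=0$, we get
$$\int h\,r^q\,dS_L=\int h\,dS_K=n|K|\,M(r)>0,$$
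$$\int r^{2q}h_K\,dS_L=n|K|\,M(r^q),\qquad\frac{|L|}{|K|}=M(r^p),$$
where $r^0=1$.

Now apply the Cauchy–Schwarz inequality in $L^2(S_L)$, then Proposition 4.1 to $K$ and $L-b$, and then Jensen's inequality. This gives
$$M(r)^2\le M(r^q)\cdot\frac1{n|K|}\int\frac{h^2}{h_K}\,dS_L\le M(r^q)\,M(r^p)\,M(r)\le M(r)^2 .$$
So equality holds throughout. Equality in the Cauchy–Schwarz inequality means that, for some $\gamma>0$,
$$h=\gamma\,r^qh_K\qquad S_L\text{-almost everywhere.}\tag{4.2}$$
In particular, $r>0$ holds $S_L$-almost everywhere. By (4.1), the measures $S_K$ and $S_L$ therefore have the same null sets.

We claim that $h=\gamma'h_L$ holds $S_L$-almost everywhere for some constant $\gamma'$. For $p=0$, this is (4.2). For $0<p<1$, equality in Jensen's inequality shows that $r$ is constant almost everywhere, and the claim again follows from (4.2).

Both $h$ and $h_L$ have integral $n|L|$ against $S_L$, so $\gamma'=1$. Thus $\langle b,u\rangle=0$ on the support of $S_L$. This support spans $\mathbb R^n$, so $b=0$ and $L$ is centered.

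If $p>0$, then $r$ is constant almost everywhere, so $S_L$ is a multiple of $S_K$ by (4.1). Since both bodies are centered, $L=sK$ for some $s>0$. The hypothesis then reads $s^{n-p}=1$, and hence $L=K$.

If $p=0$, then $|L|=|K|$, and Proposition 1.1 applies to the centered bodies $K$ and $L$. It gives the stated decomposition, and the equality of volumes gives $\prod_ia_i^{\dim K_i}=1$. $\square$

## References

[And99] B. Andrews, *Gauss curvature flow: the fate of the rolling stones*, Invent. Math. **138** (1999), 151–161.

[BB13] R. J. Berman and B. Berndtsson, *Real Monge–Ampère equations and Kähler–Ricci solitons on toric log Fano varieties*, Ann. Fac. Sci. Toulouse Math. **22** (2013), 649–711.

[BLYZ12] K. J. Böröczky, E. Lutwak, D. Yang and G. Zhang, *The log-Brunn–Minkowski inequality*, Adv. Math. **231** (2012), 1974–1997.

[BS24] K. J. Böröczky and C. Saroglou, *Uniqueness when the $L_p$ curvature is close to be a constant for $p\in[0,1)$*, Calc. Var. Partial Differential Equations **63** (2024).

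[BL76] H. J. Brascamp and E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation*, J. Funct. Anal. **22** (1976), 366–389.

[BCD17] S. Brendle, K. Choi and P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. **219** (2017), 1–16.

[Caf90] L. A. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. **131** (1990), 135–150.

[Caf00] L. A. Caffarelli, *Monotonicity properties of optimal transportation and the FKG and related inequalities*, Comm. Math. Phys. **214** (2000), 547–563.

[CFL22] S. Chen, Y. Feng and W. Liu, *Uniqueness of solutions to the logarithmic Minkowski problem in $\mathbb R^3$*, Adv. Math. **411** (2022).

[CLZ19] S. Chen, Q.-R. Li and G. Zhu, *The logarithmic Minkowski problem for non-symmetric measures*, Trans. Amer. Math. Soc. **371** (2019), 2623–2641.

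[CEK15] D. Cordero-Erausquin and B. Klartag, *Moment measures*, J. Funct. Anal. **268** (2015), 3834–3866.

[Dar26] *A proof of Dar's conjecture*, preprint, arXiv:2612.29265.

[Eld13] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. **23** (2013), 532–569.

[Fat19] M. Fathi, *Stein kernels and moment maps*, Ann. Probab. **47** (2019), 2172–2185.

[Fir74] W. J. Firey, *Shapes of worn stones*, Mathematika **21** (1974), 1–11.

[Gag93] M. E. Gage, *Evolving plane curves by curvature in relative geometries*, Duke Math. J. **72** (1993), 441–466.

[GM12] M. Giaquinta and L. Martinazzi, *An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs*, 2nd ed., Edizioni della Normale, 2012.

[Kla14] B. Klartag, *Logarithmically-concave moment measures I*, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. **2116**, Springer, 2014, 231–260.

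[Kol11] A. V. Kolesnikov, *Mass transportation and contractions*, arXiv:1103.1479.

[LSX26] Y. Liu, Q. Sun and G. Xiong, *The centered logarithmic Brunn–Minkowski inequality*, preprint, arXiv:2610.10152.

[Mil24] E. Milman, *A sharp centro-affine isospectral inequality of Szegő–Weinberger type and the $L^p$-Minkowski problem*, J. Differential Geom. **127** (2024).

[NS26] M. Novaga and A. Stancu, *High multiplicity for the planar logarithmic Minkowski problem*, preprint, arXiv:2612.07474.

[OAI26] OpenAI, *The logarithmic Brunn–Minkowski conjecture*, preprint, September 2026, github.com/openai/math.

[Sch14] R. Schneider, *Convex bodies: the Brunn–Minkowski theory*, 2nd ed., Cambridge University Press, 2014.

[WZ04] X.-J. Wang and X. Zhu, *Kähler–Ricci solitons on toric manifolds with positive first Chern class*, Adv. Math. **188** (2004), 87–103.
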